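\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claimA}{Claim A}
\newtheorem*{claimB}{Claim B}
\newtheorem*{claimC}{Claim C}
\newtheorem*{claimD}{Claim D}
\theoremstyle{remark}
\newtheorem{q}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bdry}{\partial}

\begin{document}

\title{Pinwheels and twisting numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a closed tight contact 3-manifold the twisting numbers of the Legendrian representatives of a knot are bounded above, whatever its homology class, unless the knot meets some sphere exactly once. The same argument shows that the contact width of a nontrivial knot in $S^3$ is rational and is attained.
\end{abstract}

\maketitle

\section{Introduction}

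Throughout, 3-manifolds are connected and oriented, and contact structures are positive and cooriented. The contact planes frame a Legendrian knot. The difference between this framing and a reference framing is the \emph{twisting number}. For the Seifert framing it is the Thurston--Bennequin invariant. Stabilization lowers the twisting number at will, and in an overtwisted manifold it can also be raised at will. Our subject is the following:

\begin{q}\label{question}
Let $K$ be a framed knot in a closed tight contact 3-manifold. Are the twisting numbers of the Legendrian knots isotopic to $K$ bounded above?
\end{q}

For null-homologous knots the answer is yes, by the inequality of Bennequin \cite{Be} and Eliashberg \cite{El}. Baker and Etnyre \cite{BE} extended this to knots of finite order in homology. These bounds come from a surface whose boundary runs along $K$, and a knot of infinite order has no such surface. For knots of infinite order, bounds have been found in special situations, such as linear curves in $T^3$ \cite{Ka} and fibers of circle bundles \cite{Gi2}. We know of no general result.

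There is one evident exception. If $K$ meets an embedded sphere transversely in a single point, the light bulb trick gives isotopies of $K$ that change its framing by any even number, so no bound is possible. We prove that this is the only exception, and that one bound serves for all tight contact structures at once.

\begin{thm}\label{twisting}
Let $K$ be a framed knot in a closed 3-manifold $M$, and suppose that no embedded sphere meets $K$ transversely in exactly one point. Then there is a constant $C$ such that $K$ has twisting number at most $C$ in every tight contact structure on $M$ for which it is Legendrian.
\end{thm}

Pulling back the contact structure by an isotopy turns this into an answer to Question~\ref{question}. In particular, a contact structure on a closed irreducible manifold is tight if and only if one, or equivalently every, knot type has bounded twisting.

A finer invariant was introduced by Etnyre and Honda \cite{EH}. The \emph{contact width} $w(K)$ is the supremum of the dividing slopes of the solid tori with convex boundary whose cores are isotopic to $K$. Here the meridian has slope $\infty$ and the framing has slope $0$. The width governs the Legendrian cables of $K$, and it has been computed for particular families, for instance in \cite{EH,ELT}. Its definition gives no reason for it to be rational.

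\begin{thm}\label{width}
Let $K$ be a framed knot in a closed tight contact 3-manifold, and suppose that the exterior of $K$ has incompressible boundary. Then $w(K)$ is rational, and it is the dividing slope of some solid torus with core isotopic to $K$. This applies to every nontrivial knot in the standard contact $S^3$.
\end{thm}

Both results follow from a theorem about manifolds with torus boundary. Let $X$ be compact with $\bdry X=T$ a torus. A contact structure on $X$ \emph{has slope $s$} if $T$ is convex with two dividing curves of slope $s$. It \emph{thickens to $s'$} if there is a convex torus parallel to $T$ with two dividing curves of slope $s'$. It is \emph{non-thickenable} if every convex torus parallel to $T$ has slope $s$.

We orient the circle of slopes in the direction in which the dividing slope moves as $T$ is pushed into $X$. The words ``before'' and ``after'', and the notation for intervals, refer to this orientation. For a knot exterior it is the direction of increasing slope.

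\begin{thm}\label{thicken}
Let $X$ be a compact 3-manifold whose boundary is an incompressible torus.
\begin{enumerate}
\item For every point $x$ on the circle of slopes there are Farey neighbors $a,b$ with $x\in(a,b]$ such that every tight contact structure with slope in $(a,b)$ thickens to $b$. If $x$ is rational we may take $b=x$.
\item With finitely many exceptions, the slopes of the non-thickenable tight contact structures on $X$ lie on finitely many sequences. Each sequence converges to a rational slope, and its terms come after the limit.
\end{enumerate}
\end{thm}

Statements of this kind have been obtained for particular exteriors, such as those of positive torus knots \cite{EH,ELT}, the figure-eight knot \cite{CM}, and certain knots in lens spaces \cite{MN}. Those proofs use a Seifert fibration or a genus one fibration of $X$.

One step of our proof can be phrased in the language of Honda, Kazez and Mati\'c \cite{HKM}: whether bypasses can be attached is decided by the handedness of a polygon. A \emph{pinwheel} is a polygon bounded alternately by dividing arcs and arcs of attachment, in which every arc of attachment continues past its corner in one prescribed rotational sense and does not return to the polygon. They prove that disjoint bypasses on a convex disk give a tight contact structure exactly when there is no pinwheel. We need this only for one arc at a time, but we apply it at every position along the edges of a triangulation. If $X$ does not thicken, there is a pinwheel at each position, and the dividing curves are forced into spirals of one handedness. Counting the turns of the spirals gives a weight function, from which we build an embedded surface. The handedness then determines the sign of its Euler characteristic.

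The closest earlier work is that of Colin, Giroux and Honda \cite{CGH}. They maximize the twisting along the edges of a triangulation and extract surfaces of Euler characteristic zero from the parallel dividing arcs that remain. Steps A--C below adapt their method. In \cite{CGH} the contact structure is fixed along the boundary. Here the boundary slope varies, the surfaces reach the boundary, and the new point is the signed boundary term computed in Step D.

\section{Proof of Theorem~\ref{thicken}}

We use convex surface theory \cite{Gi1,H1} freely, including Giroux flexibility and Legendrian realization. The following facts will be needed.

\begin{itemize}
\item[(F1)] In a tight manifold, a convex sphere has connected dividing set and a convex disk has no closed dividing curves. The dividing curves of a convex torus do not bound disks on either side of it.

\item[(F2)] \cite{H1} Suppose a convex torus $T=\bdry X$ has two dividing curves of slope $s$, and a bypass in $X$ is attached along a ruling of slope $d$. The new torus has two dividing curves, and their slope is the last Farey neighbor of $s$ in $(s,d]$.

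\item[(F3)] \cite{H1} A standard neighborhood of a Legendrian knot with twisting number $t$ has dividing slope $t$. It contains boundary-parallel convex tori of every rational slope less than $t$, and of no greater slope. A bypass attached from outside along a ruling, transverse to the meridian disks, on a neighborhood of negative twisting relative to that ruling raises the twisting number by one.

\item[(F4)] The local model for a standard neighborhood is the cylinder $x^2+y^2\le1$ with $\xi=\ker(\cos z\,dx-\sin z\,dy)$. Its dividing set is the double helix $z+\theta\in\pi/2+\pi\Z$. Call the vertical distance between adjacent strands a \emph{step}. Seen from outside, a strand moves two steps to its right each time it goes around the cylinder. When a convex corner of a 3-manifold is rounded, each dividing curve crossing the corner moves half a step to its right \cite{H1}. (The signs agree: give the cylinder a square cross-section.)

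\item[(F5)] On a convex sphere with connected dividing set $\Gamma$ there are two kinds of arc of attachment, and they are mirror images. Let the arc meet $\Gamma$ in $q_1,q_2,q_3$, and orient $\Gamma$ as the boundary of the hemisphere containing $[q_1,q_2]$. The two kinds correspond to the two cyclic orders of $q_1,q_2,q_3$. For attachment from a given side, one kind bounds a pinwheel with a single arc of attachment, and attaching it disconnects $\Gamma$ \cite{HKM}. The other kind is trivial, and its bypass exists in an invariant neighborhood of the sphere \cite{H2}.
\end{itemize}

Identify $T$ with $\R^2/\Z^2$, and write $s$ both for a slope and for a primitive vector representing it. Let $u\cdot v$ be the Euclidean inner product. Let $\langle u,v\rangle$ be the intersection form, with the sign that makes it positive when $u$ and $v$ point in nearly the same direction and $u$ comes just before $v$.

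Fix an ideal triangulation of $X$ \cite{Ma} and truncate it. Its edges become properly embedded arcs $e_1,\dots,e_k$. Their endpoints are the vertices of a triangulation $\Theta$ of $T$. After an isotopy, each edge of $\Theta$ is a concatenation of straight segments. Fix an open set $U$ of slopes containing the slopes of all these segments.

\begin{prop}\label{dichotomy}
There are a constant $C_0$ and finitely many pairs $(\beta,\chi)$, with $0\neq\beta\in H_1(T;\Z)$ and $\chi\le0$, having the following property. If $\xi$ is a tight contact structure on $X$ with slope $s$ and $|s|\ge C_0$, then either
\begin{enumerate}
\item[(i)] there is a bypass in $X$ attached along a straight segment with slope in $U$, or
\item[(ii)] $s\cdot\beta>0$ and $\langle s,\beta\rangle=\chi$ for one of the pairs.
\end{enumerate}
\end{prop}

\begin{proof}[Reduction of Theorem~\ref{thicken} to Proposition~\ref{dichotomy}]
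Let $E$ be the set of slopes for which $|s|<C_0$ or (ii) holds. For a fixed pair, the solutions of (ii) lie on a ray parallel to $\beta$. If $\chi=0$ they have the slope of $\beta$. If $\chi<0$ their slopes converge to that of $\beta$ and eventually come just after it. In case (i) the structure thickens to a different slope, by (F2). Hence all non-thickenable slopes lie in $E$, which proves part (2).

For part (1), choose $\Theta$ and $U$ so that $x\notin\overline U$. The set $E$ misses an interval ending at $x$. If $x$ is irrational, it misses a whole neighborhood of $x$. So there are Farey neighbors $a,b$ with $x\in(a,b]$, and $b=x$ if $x$ is rational, such that $(a,b)$ misses $E$ and $[a,b]$ misses $U$.

Let $\xi$ have slope $s\in(a,b)$, and write $s=pa+qb$ with $p,q>0$. Then (i) holds. Farey edges do not cross, so all neighbors of $s$ lie in $[a,b]$. By (F2), $\xi$ thickens to the last neighbor of $s$ in $(s,b]$. This is a Farey parent of $s$, and has a smaller value of $p+q$. Repeating the argument on the smaller copy of $X$, we reach $b$.
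\end{proof}

We now prove Proposition~\ref{dichotomy}. Let $\xi$ be tight with slope $s$, where $|s|$ is large, and assume that (i) fails. A quantity is called \emph{bounded}, or $O(1)$, if it is bounded in terms of the triangulation and $\Theta$, independently of $\xi$ and $s$.

\subsection{Step A: cutting into balls}

Isotope $\xi$ so that $\Gamma_T$ consists of two evenly spaced closed geodesics. Since $|s|$ is large, a small perturbation of $\Theta$ puts the endpoints of the $e_i$ on $\Gamma_T$. We keep the segments straight, transverse to $\Gamma_T$, and with slopes in $U$, and we keep their other endpoints off $\Gamma_T$.

Make the $e_i$ Legendrian, remove thin standard neighborhoods of them, and round the corners. What is left is a handlebody $H$ with convex boundary. The surface $\bdry H$ consists of a punctured torus $T_0\subset T$ and one \emph{tube} for each $e_i$. We call the circles between $T_0$ and the tubes \emph{seams}. Each seam meets the dividing set twice, and each tube carries two dividing arcs running from end to end.

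The 2-cells of the triangulation meet $H$ in disks $D_1,\dots,D_l$, which cut $H$ into balls. Each curve $\bdry D_j$ is a concatenation of \emph{sides}. A side is either a straight segment in $T_0$ or an arc running the length of a tube. We put the sides in the tubes in minimal position with respect to the dividing set, keeping their endpoints fixed.

By stabilizing the $e_i$, we arrange that every tube has negative twisting relative to its sides, and that each of these sides meets the dividing set. Among all choices with these properties, take one with the fewest intersections on the sides in the tubes. Call a side \emph{long} if it meets the dividing set at least six times, and \emph{short} otherwise.

\begin{claimA}
No bypass in $H$ is attached along a subarc of a long side.
\end{claimA}

\begin{proof}
For a side in $T_0$, such a bypass would give (i). For a side in a tube, it would remove one full twist from that tube, by (F3). Each side in the tube would lose two intersections. The intersection numbers of these sides differ by at most two, so all would remain positive. This contradicts minimality.
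\end{proof}

Each $\bdry D_j$ and each component of $\bdry H\setminus\bigcup\bdry D_j$ meets the dividing set. We may therefore make the curves $\bdry D_j$ Legendrian and the disks convex. Cut along the disks and round the corners. By (F1), each resulting ball $B$ has a connected dividing set $\Gamma_B$.

Each side appears twice on the boundaries of the balls. Push each copy slightly into the part that comes from $\bdry H$, and call it a \emph{side of $B$}. The sides and seams divide $\bdry B$ into disks, called \emph{faces}. A face is a copy of some $D_j$, a rectangle in a tube, or a polygon in $T_0$. This cell structure does not depend on $\xi$ or $s$. A \emph{chord} is a component of the complement of the sides in $\Gamma_B$.

\subsection{Step B: pinwheels and spirals}

Let $\sigma$ be a long side of $B$, meeting $\Gamma_B$ in the consecutive points $p_1,\dots,p_n$. By Claim A and (F5), every subarc $[p_i,p_{i+2}]$ bounds a pinwheel for attachment from inside $B$.

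\begin{claimB}
The points lie on $\Gamma_B$ in the cyclic order
$$p_1,\ p_3,\ p_5,\ \dots,\ p_6,\ p_4,\ p_2 .$$
Thus $\Gamma_B$ crosses $\sigma$ as a double helix, closed up at both ends, crosses a vertical segment. The helix has the handedness of the one in {\rm(F4)}.
\end{claimB}

\begin{proof}
Suppose $p_1,\dots,p_m$ are in this order, where $m\ge3$. The segments $[p_m,p_{m+1}]$ and $[p_{m-2},p_{m-1}]$ are disjoint and lie in the same hemisphere. So $p_{m+1}$ lies on the arc of $\Gamma_B$ from $p_{m-2}$ to $p_{m-1}$ that contains $p_m$.

The triples $(p_{m-2},p_{m-1},p_m)$ and $(p_{m-1},p_m,p_{m+1})$ are of the same kind, and they start in opposite hemispheres. By (F5), their cyclic orders are opposite with respect to a fixed orientation of $\Gamma_B$. This places $p_{m+1}$ between $p_m$ and $p_{m-1}$, and completes the induction.

The kind of the triples determines the handedness of the helix. A vertical arc on the cylinder of (F4) is not trivial from the inside, since its bypass would exist and would produce a smaller neighborhood with greater twisting, contrary to (F3). So the cylinder shows the handedness that goes with pinwheels.
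\end{proof}

Let $\gamma_i$ be the arc of $\Gamma_B$ from $p_i$ to $p_{i+2}$ that does not contain $p_{i+1}$. We call it a \emph{turn} of $\sigma$. Its interior misses $\sigma$, and its two ends approach $\sigma$ from opposite directions. The turns $\gamma_i$ and $\gamma_{i+1}$, together with $[p_i,p_{i+1}]$ and $[p_{i+2},p_{i+3}]$, bound a rectangle $S_i$, which we call a \emph{strip}. Claim B also gives the following.

\begin{itemize}
\item[($*$)] If an arc of $\Gamma_B$ joins $p_i$ to $p_{i+1}$ without otherwise meeting $\sigma$, then $i=1$ or $i=n-1$.
\end{itemize}

\subsection{Step C: from turns to surfaces}

Let $Z\subset\bdry B$ be the union of the seams, the short sides, and the two end portions of each long side, taken up to the second intersection point. The set $Z$ consists of boundedly many arcs, each meeting $\Gamma_B$ boundedly many times. So it meets boundedly many of the closed strips of a long side $\sigma$.

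Suppose $S_i$ misses $Z$. Then the other sides meet $S_i$ in arcs with endpoints on $\gamma_i\cup\gamma_{i+1}$. None of these arcs has both ends on the same turn, since by ($*$) an innermost one would lie in $Z$. Hence $\gamma_i$ and $\gamma_{i+1}$ are \emph{parallel}: they cross the same sides and faces in the same order, and they meet each side in adjacent points.

Call $\gamma_i$ \emph{regular} if $S_{i-2},\dots,S_{i+1}$ are all defined and miss $Z$. All but boundedly many turns are regular. The \emph{itinerary} of a turn is the cyclic sequence of sides and faces through which it passes.

A \emph{loop} is a simple closed curve in $\bdry B$ that misses the seams and the endpoints of the sides, and crosses each side at most once. Loops are taken up to isotopy through such curves. Since the faces are disks, a loop is determined by its itinerary, and there are finitely many loops.

\begin{claimC}
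There are pairwise disjoint loops $\ell$ in $\bdry B$, and for each of them a family of $w_\ell>0$ regular turns with the itinerary of $\ell$, such that no chord lies in two of these turns and all but boundedly many chords lie in one.
\end{claimC}

\begin{proof}
Let $\gamma_i$ be a regular turn of $\sigma$, and suppose it crosses another side $\sigma'$ at $q$. The parallel turns $\gamma_{i+1}$ and $\gamma_{i+2}$ cross $\sigma'$ at the next two points $q'$ and $q''$. The path from $q$ to $q''$ along $\gamma_i\cup\gamma_{i+2}$ avoids $q'$, so it is a turn of $\sigma'$. In particular it does not meet $\sigma'$ in between. The same holds in the other direction, using $\gamma_{i-1}$ and $\gamma_{i-2}$. We draw two conclusions.
\begin{enumerate}
\item[(a)] The turn $\gamma_i$ crosses each other side at most once. So a small perturbation of $\gamma_i\cup[p_i,p_{i+2}]$ is a loop with the itinerary of $\gamma_i$.
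\item[(b)] If $\gamma_i$ meets a side $\sigma'$, then every chord of $\gamma_i$ lies in a turn of $\sigma'$ with the same itinerary.
\end{enumerate}
Apply (b) to a side on which a given chord ends. It shows that all regular turns containing that chord have the same itinerary.

For each loop $\ell$ that arises in (a), choose a side $\sigma_\ell$ that it crosses. Take all the regular turns of $\sigma_\ell$ with the itinerary of $\ell$, let $w_\ell$ be their number, and discard $\ell$ if $w_\ell=0$. Distinct turns of one side share no chord, and neither do regular turns with different itineraries.

Next we count the chords that have been missed. An irregular turn of a side contains at most two chords that end on that side. So all but boundedly many chords lie in some regular turn. By (b), such a chord lies in a turn of some $\sigma_\ell$ with the itinerary of $\ell$. It is missed only if this turn is irregular. There are boundedly many such turns, and each has boundedly many chords because it has the itinerary of a loop.

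Finally, consider regular turns $\gamma_i$ of $\sigma$ and $\gamma'$ of any side, and close each of them up as in (a). Suppose the two closed curves meet. After exchanging their roles if necessary, either the turns share a chord or $\gamma'$ contains one of $p_i,p_{i+1},p_{i+2}$. In the second case $\gamma'$ shares a chord with one of $\gamma_{i-2},\dots,\gamma_{i+2}$, and by (b) it has the itinerary of that turn. In both cases $\gamma'$ and $\gamma_i$ have the same itinerary. Thus distinct loops have disjoint representatives.
\end{proof}

Let $\mathcal L$ be the set of loops obtained from all the balls, and let $w=(w_\ell)$ be the vector of weights. The \emph{type} of an arc in a face is the pair of sides that it joins. For each $D_j$ and each type, we impose a \emph{matching equation}: the total weight of the loops containing an arc of that type must be the same on the two copies of $D_j$. Write this system as $Aw=0$.

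By Claim C, both totals differ by $O(1)$ from the number of arcs of $\Gamma_{D_j}$ of that type. (Rounding affects the types only of arcs ending next to an endpoint of a side.) Hence $|Aw|=O(1)$. Hoffman's error bound \cite{Ho} states that, for a fixed matrix $A$, every vector $w\ge0$ lies within a constant multiple of $|Aw|$ of the cone $\{v\ge0:Av=0\}$. Only finitely many matrices occur here. So there is a real solution $w'\ge0$, supported on $\mathcal L$, with
$$|w-w'|=O(1).$$

A nonnegative integral solution supported on $\mathcal L$ defines a surface, as in normal surface theory. Take the prescribed number of disjoint copies of each loop and fill them with disjoint disks in the balls. The matching equations let us glue these disks along the $D_j$ to form a properly embedded surface $G^\circ\subset H$. It misses the seams, and it meets each tube in meridians. Capping off these meridians gives a properly embedded surface $G\subset X$, possibly nonorientable.

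The cone of solutions is generated by finitely many integral vectors, and there are finitely many possibilities for $\mathcal L$. Passing to components, we can write
$$w'=\sum_m c_m\,G_m,\qquad c_m\ge0,$$
where the $G_m$ are connected surfaces made from loops in $\mathcal L$. They belong to a finite list that does not depend on $\xi$ or $s$.

Orient both curves of $\Gamma_T$ in the direction $s$. A side in $T_0$ is straight, so $\Gamma_T$ always crosses it in the same direction. Each arc of $\bdry G_m$ has the type of a chord, and we orient it like that chord. These orientations fit together and define a class $\beta_m\in H_1(T;\Z)$. Only finitely many classes can arise in this way.

By Claim C, the weighted number of points of $\sum c_m\bdry G_m$ on any side in $T_0$ differs by $O(1)$ from the number of points of $\Gamma_T$. A class in $H_1(T)$ is determined by its intersection numbers with cycles in $\Theta$. Therefore
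\begin{equation}\label{classes}
\sum_m c_m\beta_m=2s+O(1).
\end{equation}

\subsection{Step D: the Euler characteristic}

\begin{claimD}
For each $m$, we have $\chi(G_m)=\langle s,\beta_m\rangle$.
\end{claimD}

\begin{proof}
Give each side a coordinate in which the points of $\Gamma_{\bdry H}$ are consecutive integers. The endpoints of the $\Gamma_{D_j}$ then lie at half-integers.

Let $\alpha$ be an arc of a loop of $\mathcal L$, lying in some face. The dividing arcs of the same type as $\alpha$ have consecutive endpoints on both sides. Indeed, an arc lying between two of them either has that type or has both ends on one side, and the second possibility is excluded by ($*$).

Travel along $\alpha$. At each end, replace the coordinate by its negative if necessary, so that it increases to the right. The dividing arcs of the type of $\alpha$ then join $y$ to $y+h(\alpha)$ for a constant $h(\alpha)$, which we call the \emph{shift}. In a copy of $D_j$ we compute the shift from $\Gamma_{D_j}$, before rounding. The shift is unchanged if we travel along $\alpha$ in the other direction. It changes sign if the orientation of the face is reversed. We orient faces as parts of the spheres $\bdry B$.

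Consider a loop in $\mathcal L$ with $r$ arcs in copies of the $D_j$. It also has $r$ arcs in $\bdry H$, and it crosses $2r$ rounded corners. By Claim B, a turn with this itinerary ends two steps to the right of its starting point. By (F4), each corner contributes half a step to the right. Hence
\begin{equation}\label{oneloop}
\sum_{\alpha\subset\ell}h(\alpha)=2-r .
\end{equation}

Write $G=G_m$. Suppose $G^\circ$ is made of $f$ disks glued along $g$ arcs in the $D_j$, so that $\chi(G^\circ)=f-g$. Add up \eqref{oneloop} over these disks. Each of the $g$ arcs appears twice, on oppositely oriented copies of some $D_j$, so its two shifts cancel. For a component $c$ of $\bdry G^\circ$, let $h(c)$ be the sum of the shifts of its arcs. We obtain
$$\sum_{c\subset\bdry G^\circ}h(c)=2f-2g=2\chi(G^\circ).$$

A meridian of a tube has shift $2$ on the boundary of the standard neighborhood, by (F4). The orientation of $\bdry H$ is the opposite one, so $h(c)=-2$. Capping off such a meridian adds one to the Euler characteristic. Therefore
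$$\sum_{c\subset\bdry G}h(c)=2\chi(G).$$

It remains to compute $h(c)$ for $c\subset T$. Lift to $\R^2$ and number the lifts of $\Gamma_T$ consecutively. Following a dividing arc preserves this number. Going once around $c$ translates the initial side by $[c]$, and this translation crosses $2\langle s,[c]\rangle$ lines, up to a universal sign. So $h(c)=\pm2\langle s,[c]\rangle$, with a sign that is the same in all situations.

To find the sign, take for $T$ the boundary of a standard neighborhood of very negative twisting, oriented as that boundary, and take for $c$ its meridian. Then $h(c)=2$ by (F4). As the torus is pushed into the neighborhood its slope moves toward the meridian, so $s$ comes just before $[c]$, and $\langle s,[c]\rangle=1$. The sign is therefore $+$. Summing over the components of $\bdry G$ proves the claim.
\end{proof}

We can now finish the proof of Proposition~\ref{dichotomy}. If $|s|$ is large, \eqref{classes} shows that $s\cdot\beta_m>0$ for some $m$. In particular $\beta_m\ne0$, so the connected surface $G_m$ has an essential boundary component. Since $T$ is incompressible, $G_m$ is not a disk, and hence $\chi(G_m)\le0$. By Claim D, alternative (ii) holds for the pair $(\beta_m,\chi(G_m))$, which belongs to a fixed finite list. \qed

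\begin{rmk}
Claim D agrees with the known examples. For the positive torus knot $T_{p,q}$, the non-thickenable solid tori found in \cite{ELT} have slopes $(pq-p-q)/k$ in our convention. They decrease to the Seifert slope, and $pq-p-q$ is minus the Euler characteristic of the Seifert surface. For the figure-eight knot, the surgery coefficients not covered in \cite{CM} fill out $[-4,-3)$, $[0,1)$ and $[4,5)$. These intervals begin at the three boundary slopes of the knot.
\end{rmk}

\section{Proofs of Theorems~\ref{twisting} and \ref{width}}

\begin{proof}[Proof of Theorem~\ref{twisting}]
Let $X$ be the exterior of $K$. Suppose $K$ is Legendrian with twisting number $t$ in a tight contact structure. The complement of a standard neighborhood of $K$ is then a tight contact structure on $X$ with slope $t$.

First suppose $\bdry X$ is incompressible. Apply Theorem~\ref{thicken}(1) with $x=b=\infty$. The slope $a$ is then an integer, and it depends only on the framed knot. If $t>a$, the exterior thickens to $\infty$. The resulting torus bounds a solid torus and has meridional dividing curves, contradicting (F1). Hence $t\le a$.

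Now suppose a curve of slope $x$ bounds a disk in $X$. By hypothesis $x\neq\infty$, since otherwise this disk and a meridian disk would form a sphere meeting $K$ once. If $t>x$, the standard neighborhood contains a convex torus of slope $x$, by (F3). Its dividing curves bound disks on the outside, which again contradicts (F1). Hence $t\le x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{width}]
A tight solid torus with dividing slope $s$ contains convex tori with two dividing curves of every rational slope at most $s$ \cite{H1}. In particular it contains a Legendrian core with twisting number $\lfloor s\rfloor$. So $w(K)$ is finite by Theorem~\ref{twisting}, and in its definition we may assume there are two dividing curves.

Suppose $w(K)$ is not attained. Apply Theorem~\ref{thicken}(1) with $x=w(K)$. Some solid torus with core isotopic to $K$ has slope in $(a,x)$, so it lies in a larger one of slope $b$. The slope $b$ is not $\infty$, by (F1), and $b\ge x$. This contradicts the assumption. So $w(K)$ is a dividing slope, and is therefore rational.
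\end{proof}

\begin{rmk}
Consider $\ker(\cos r\,dz+r\sin r\,d\theta)$ on $\R^2\times S^1$. The closed tube $\{r\le\pi\}$ contains an overtwisted disk. The open tube $\{r<\pi\}$ is tight, but it contains Legendrian cores with arbitrarily large twisting number. By Theorem~\ref{twisting}, a closed irreducible contact manifold that contains the open tube is already overtwisted.
\end{rmk}

\section{Thickening and Dehn surgery}

Theorem~\ref{thicken} also bears on a question of Conway and Min \cite{CM}.

\begin{q}\label{cm}
Let $K\subset S^3$ be a fibered knot, and let $r\in[0,1)$ be rational. Is the number of isotopy classes of tight contact structures on $S^3_{n+r}(K)$ independent of $n$, once the integer $n$ is large?
\end{q}

We can give a partial answer, which does not require $K$ to be fibered. For $\rho\in\mathbb Q$, consider a solid torus with meridian of slope $\rho$ and two dividing curves of slope $\infty$. Let $\nu(\rho)$ be the number of tight contact structures on it. This number is finite \cite{H1}, and it depends only on $\rho$ modulo $1$.

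\begin{prop}\label{surgery}
For every hyperbolic knot $K\subset S^3$ there are constants $n_0$ and $C$ such that, for all rational $\rho>n_0$, the manifold $S^3_\rho(K)$ carries at most $C\,\nu(\rho)$ tight contact structures up to isotopy. In particular, for hyperbolic $K$ the number in Question~\ref{cm} is bounded as $n\to\infty$.
\end{prop}

\begin{proof}
Let $X$ be the exterior of $K$, and let $a$ be given by Theorem~\ref{thicken}(1) for $x=\infty$. Choose $n_0\ge a$ so large that $S^3_\rho(K)$ is hyperbolic for all $\rho>n_0$.

Let $\xi$ be tight on $S^3_\rho(K)$. Make the core of the surgery torus Legendrian, with very negative twisting. Its exterior has slope slightly greater than $\rho$, so it thickens to $\infty$. Thus $\xi$ is the union of a tight contact structure on $X$ with slope $\infty$ and one of $\nu(\rho)$ structures on the solid torus. By Giroux flexibility we may fix the germ along $\bdry X$.

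The closed manifold is irreducible and atoroidal, so $\xi$ has no Giroux torsion. We now use the relative finiteness theorem of \cite{CGH}. It states that the tight contact structures on a compact manifold, with a given germ along the boundary and given torsion, form finitely many orbits under isotopies relative to the boundary and Dehn twists along tori. Let $C$ be the number of these orbits for $X$. Dehn twists along tori are isotopic to the identity in $S^3_\rho(K)$, so there are at most $C\,\nu(\rho)$ possibilities for $\xi$.
\end{proof}

Proposition~\ref{surgery} does not show that the number is eventually constant. For that one would have to compare different thickenings of the same torus, whereas Proposition~\ref{dichotomy} only produces one. Theorem~\ref{twisting} leaves a related matter open. It bounds the twisting number but says nothing about rotation numbers, and so it does not bound the relative self-linking numbers of transverse knots of infinite order in homology.

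\end{document}
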